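\documentclass[a4paper,12pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{dummy}{dummy}[section]
\newtheorem{lemma}[dummy]{Lemma}
\newtheorem{theorem}[dummy]{Theorem}
\newtheorem{corollary}[dummy]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[dummy]{Definition}
\newtheorem{example}[dummy]{Example}
\newtheorem{remark}[dummy]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\del}{\partial}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\vol}{\operatorname{vol}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Squeezing complements of Lagrangian skeleta in all dimensions}
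\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}

\begin{abstract}
We show that the ball of dimension $2n \geq 6$ embeds symplectically into an arbitrarily thin cylinder once finitely many Lagrangian planes are removed, as Opshtein--Schlenk proved in dimension four. The embedding comes from an integrable system with noncompact fibers on a Fermat hypersurface. When the capacity of the ball is more than twice that of the cylinder, we deduce that the least dimension of a set whose removal permits such an embedding is exactly $n$. For large ratios we also determine its least $n$-dimensional measure up to a constant factor.
\end{abstract}

\maketitle

\section{Introduction}
For $a > 0$ we write
\begin{align*}
B^{2n}(a) = \{ z \in \bC^n \mid \pi |z|^2 < a \}, \quad
D(a) = B^2(a), \quad
Z^{2n}(a) = D(a) \times \bC^{n-1}.
\end{align*}
Gromov's non-squeezing theorem \cite{Gro} says that $B^{2n}(a)$ does not embed symplectically into $Z^{2n}(b)$ when $b < a$. Sackel--Song--Varolgunes--Zhu \cite{SSVZ} raised the problem of measuring this failure: how small can a closed subset $E \subset B^{2n}(a)$ be, if its complement embeds into $Z^{2n}(b)$? For $n = 2$ they proved that $E$ has Minkowski dimension at least $2$, and that the bound is attained when $a \leq 2b$. In an appendix, Brendel extended the range to $a < 3b$.

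The remaining ratios in dimension four were settled by Opshtein--Schlenk. Let
\begin{align*}
S_k = \{ z \in \bC \mid z^k \in \bR_{\geq 0} \}, \quad
\Delta_k = S_k \times \cdots \times S_k \subset \bC^n.
\end{align*}
The set $\Delta_k$ is the union of $k^n$ orthants, each lying in a Lagrangian plane.

\begin{theorem}[\cite{OS}] \label{thm:OS}
For $n = 2$ there is a symplectic embedding $B^4(a) \setminus \Delta_k \hookrightarrow Z^4(2a/k)$.
\end{theorem}

To our knowledge, the problem has remained open for $n \geq 3$. Multiplying Theorem \ref{thm:OS} by $\bC^{n-2}$ gives removable sets of dimension $2n - 2$, which is also the dimension of the symplectic barriers of Haim-Kislev--Hind--Ostrover \cite{HHO}. Biran's work \cite{Bir} shows in all dimensions that the complement of $\Delta_k$ has small Gromov width, but this gives no embedding into a cylinder. The complement is a thin disk bundle over a symplectic hypersurface. Opshtein--Schlenk embed this hypersurface into a hypersurface of the target, and their argument depends on both being surfaces.

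One step of our proof is suggested by mirror symmetry. Gammage--Shende \cite{GS} attached to a fanifold a Weinstein manifold whose skeleton projects onto the fanifold. Morimura \cite{Mor} lifted this projection from the skeleton to the ambient manifold, as a stratified integrable system in which the fibers are allowed to be noncompact. A basic example is a very affine hypersurface, lying over the intersection of a fan with a sphere. The hypersurface relevant to $\Delta_k$ is an affine Fermat hypersurface, and its skeleton also projects onto such a sphere. We lift this projection in the same spirit. The lift has no critical points, and it is the base component of a symplectic immersion into the cotangent bundle of the sphere. An immersion turns out to be enough, because the thin disk direction can separate its sheets. Our main result is the following.

\begin{theorem} \label{thm:main}
For all $n \geq 3$ and $k \geq 1$ there is a symplectic embedding
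\begin{align*}
B^{2n}(a) \setminus \Delta_k \hookrightarrow Z^{2n}(2a/k)
\end{align*}
with bounded image.
\end{theorem}

The constant is the same as in dimension four. As $k \to \infty$ it is optimal up to a factor of $2$; see Remark \ref{rmk:sharp}. The separation of sheets is a form of symplectic folding \cite{LM}. It is modeled on Guth's embedding of the product of a punctured torus and a disk \cite{Gut}, and on the classical Lagrangian embedding of the product of an immersed Lagrangian and a circle \cite{ALP}.

The orthants of $\Delta_k$ crowd near the origin, so $\Delta_k$ is much larger than necessary. A more economical choice is a product of grids, which was also treated in \cite{OS} for $n = 2$. Let $\Gamma = (\bZ \times \bR) \cup (\bR \times \bZ) \subset \bC$.

\begin{theorem} \label{thm:grid}
Let $n \geq 3$ and $c > 2n$. For every bounded open set $U \subset \bC^n$ there is a symplectic embedding $U \setminus \Gamma^n \hookrightarrow Z^{2n}(c)$.
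\end{theorem}

Together with a lower bound, this answers the problem of \cite{SSVZ} for $a > 2b$. We denote by $\cH^d$ the $d$-dimensional Hausdorff measure.

\begin{theorem} \label{thm:size}
Let $n \geq 3$ and $a > 2b$. Let $m(a, b)$ be the infimum of $\cH^n(E)$ over all relatively closed $E \subset B^{2n}(a)$ such that $B^{2n}(a) \setminus E$ embeds symplectically into $Z^{2n}(b)$. Then
\begin{align*}
c_n \frac{(\sqrt{a} - \sqrt{2b})^{2n}}{b^{n/2}}
\leq m(a, b) \leq
C_n \frac{a^n}{b^{n/2}},
\end{align*}
where $c_n, C_n > 0$ depend only on $n$. The least Hausdorff dimension of such a set $E$ is $n$, and so is the least Minkowski dimension.
\end{theorem}

In particular, $m(a, b)$ is comparable to $a^n b^{-n/2}$ for $a \geq 3b$. Theorem \ref{thm:main} has two further consequences. The second extends the Legendrian barriers of \cite{OS} to all dimensions.

\begin{corollary} \label{cor:applications}
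Let $n \geq 3$.
\begin{itemize}
\item[(1)]
The set $B^{2n}(a) \setminus \Delta_k$ embeds symplectically into $B^{2n-2}(C'_n a/k) \times \bC$, where $C'_n$ depends only on $n$.
\item[(2)]
Let $S \subset B^{2n}(a)$ be the smooth boundary of a star-shaped domain, with its standard contact form. For every closed Legendrian $\Lambda \subset S \setminus \Delta_k$ there is a Reeb chord of length at most $2a/k$ from $\Lambda$ to $\Lambda \cup (\Delta_k \cap S)$.
\end{itemize}
\end{corollary}

Two questions are not settled here. For $b < a \leq 2b$ our removable sets still have dimension $n$, but we do not prove that this is the least possible. Also, in dimension four \cite{OS} contains volume filling versions of Theorem \ref{thm:OS}. Our embeddings occupy a very large part of the $\bC^{n-1}$-factor, and we do not obtain their analogues.

\section{Fermat skeleta}
We equip $\bC^N$ with $\lambda_0 = \frac{1}{2} \sum (x_j dy_j - y_j dx_j)$ and $\omega_0 = d\lambda_0$. The flow of a vector field $\xi$ is denoted by $\xi^t$. On a K\"ahler manifold we put $d^c \psi = d\psi \circ J$. If $\lambda = -d^c \psi$ is a primitive of the K\"ahler form, then its Liouville vector field is the gradient of $\psi$.

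Theorem \ref{thm:main} is trivial for $k \leq 2$, and it is invariant under rescaling. Until the end of Section \ref{sec:proof} we therefore assume $k \geq 3$, $n \geq 3$ and $a = \pi$, and we write $B$ for the unit ball of $\bC^n$.

\begin{definition}
We put
\begin{align*}
Y_N = \{ z \in \bC^N \mid z_1^k + \cdots + z_N^k = 1 \}, \quad
K_N = \{ z \in Y_N \mid z_j^k \in \bR_{\geq 0} \text{ for all } j \}.
\end{align*}
An \emph{open face} of $K_N$ is a subset obtained by prescribing which coordinates vanish and the arguments of the others. The \emph{symmetries} of $Y_N$ are the maps generated by complex conjugation and by the multiplications of the coordinates by $k$-th roots of unity.
\end{definition}

The set $K_N$ is Pham's join \cite{Pha} of $N$ sets of $k$ points, so it is compact and $(N-2)$-connected. Each open face is a simplex with barycentric coordinates $t_j = z_j^k$. The following is well known; compare \cite{Bir}.

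\begin{lemma} \label{lem:skeleton}
Equip $Y_N$ with a Riemannian metric invariant under the symmetries, and let $\psi = h(|z|^2)$ with $h' > 0$. The forward gradient trajectory of $\psi$ through a point stays in a compact set if and only if the point lies in $K_N$.
\end{lemma}
\begin{proof}
The gradient is tangent to the fixed locus of any group of symmetries. Hence its flow preserves each set $\{ z_j = 0 \}$, and each set on which every coordinate is a real multiple of a given $k$-th root of unity. It therefore preserves each open face. This proves the ``if'' part.

At a critical point we have $\bar{z}_j = c z_j^{k-1}$ for some $c \in \bC$ and all $j$. Then $|z_j|^2 = c z_j^k$, and summation gives $c = |z|^2 > 0$. Thus $z_j^k \geq 0$, and the nonzero $|z_j|$ are equal. So every critical point is the barycenter $p$ of an open face $\sigma$. There are finitely many of them, and a forward trajectory in a compact set converges to one.

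The tangent space at $p$ is the sum of $T_p \sigma$, $J T_p \sigma$ and the coordinate lines with $p_j = 0$. By symmetry the summands are orthogonal for the Hessian of $|z|^2$. The Hessian is negative definite on $T_p \sigma$, as $\sum t_j^{2/k}$ is strictly concave. It is positive definite on $J T_p \sigma$, as $|z|^2$ is strictly plurisubharmonic. It is positive definite on the coordinate lines, as $k \geq 3$. Hence $p$ is nondegenerate and its stable manifold agrees with $\sigma$ near $p$. Since $\sigma$ is invariant, it contains the whole stable manifold.
\end{proof}

Let $P = \bC\bP^n = S^{2n+1} / S^1$, with the Fubini--Study form $\omega$ which pulls back to $\omega_0$. We put
\begin{align*}
F = z_0^k + \cdots + z_n^k, \quad
V = \{ F = 0 \}, \quad
H = \{ z_0 = 0 \}, \quad
X = V \setminus H.
\end{align*}
The map $w \mapsto [\sqrt{1 - |w|^2} : w]$ identifies $(B, \omega_0)$ with $(P \setminus H, \omega)$.

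\begin{example} \label{eg:complement}
The form $\lambda_0 - \frac{1}{2k} d \arg F$ on $S^{2n+1} \setminus \{ F = 0 \}$ descends to a primitive $\lambda$ of $\omega$ on $P \setminus V$. Let $\xi$ be its Liouville vector field. Under the finite covering $Y_{n+1} \to P \setminus V$, the form $\lambda$ pulls back to $-d^c (\frac{1}{4} \log |z|^2)$. By Lemma \ref{lem:skeleton}, the forward $\xi$-trajectory of a point stays in a compact subset of $P \setminus V$ exactly when the point lies in the image $\bar{\Delta}$ of $K_{n+1}$. We have $\bar{\Delta} \cap B = \Delta_k \cap B$.
\end{example}

\begin{example} \label{eg:hypersurface}
With $f(w) = w_1^k + \cdots + w_n^k$ we have
\begin{align} \label{eq:X}
X = \{ w \in B \mid f(w) = -(1 - |w|^2)^{k/2} \}.
\end{align}
Let $\lambda_X = \lambda_0 |_X$, with Liouville vector field $\xi_X$. In the affine coordinates $\zeta_j = z_j / z_0$ we have $X = \{ \sum \zeta_j^k = -1 \}$ and $\lambda_X = -d^c \psi$, where $\psi = \frac{1}{4} \log (1 + |\zeta|^2)$. Multiplication by $e^{i\pi/k}$ identifies $X$ with $Y_n$. Under this identification $K_n$ becomes
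\begin{align*}
K = \{ w \in X \mid w_j^k \in \bR_{\leq 0} \text{ for all } j \}.
\end{align*}
Since $\psi$ is exhausting, $\xi_X^t$ is defined on all of $X$ for $t \leq 0$. Since $n \geq 3$, the manifold $X$, which has the homotopy type of $K$, is simply connected.
\end{example}

\begin{lemma} \label{lem:compression}
For every neighborhood $U$ of $K$ in $X$ we have $\xi_X^{-T}(X) \subset U$ for all large $T$.
\end{lemma}
\begin{proof}
In terms of unit representatives, $\psi = -\frac{1}{2} \log |z_0|$. The metric extends smoothly to $V$, and $z_0$ vanishes transversely along $V \cap H$. Hence $\xi_X(\psi) = |\nabla \psi|^2 \geq c e^{4\psi}$ outside a compact sublevel set $X_0 \supset K$, for some $c > 0$. It follows that all backward trajectories enter $X_0$ within a fixed time. The compact sets $\xi_X^{-t}(X_0)$ decrease with $t$, and their intersection is $K$ by Lemma \ref{lem:skeleton}.
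\end{proof}

\section{Biran's decomposition explained}
By \cite{Bir}, the complement $P \setminus \bar{\Delta}$ is a disk bundle over $V$. We need the bundle to be compatible with $H$, so we include a proof. We obtain the compatibility from the group $G$ of $k$-th roots of unity acting on $z_0$, which preserves $\omega$, $V$ and $\lambda$.

\begin{definition}
Let $\pr \colon \nu \to V$ be the Hermitian normal bundle, with radial coordinate $r$. Its first Chern class is $k[\omega] / \pi$. Hence it has a $G$-invariant unitary connection form $\alpha$, equal to the angular form on each fiber, with $d\alpha = -2k \pr^* \omega$. We put
\begin{align*}
\cN = \{ r^2 < 1/k \} \subset \nu, \quad
\lambda_\cN = \left( \frac{r^2}{2} - \frac{1}{2k} \right) \alpha.
\end{align*}
\end{definition}

The form $d\lambda_\cN = (1 - kr^2) \pr^* \omega + r dr \wedge \alpha$ extends to a symplectic form on $\cN$. The Liouville vector field of $\lambda_\cN$ is
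\begin{align} \label{eq:model}
\xi_\cN = \frac{r^2 - 1/k}{2r} \del_r.
\end{align}
It points toward the zero section, and its flow is defined for all negative times.

\begin{lemma} \label{lem:bundle}
There is a $G$-equivariant symplectic embedding $\Psi \colon P \setminus \bar{\Delta} \hookrightarrow \cN$.
\end{lemma}
\begin{proof}
By the equivariant symplectic neighborhood theorem, we may identify a neighborhood of $V$ in $P$ with a neighborhood of the zero section, inducing the identity on normal bundles. Take a local unitary fiber coordinate $u = re^{i\vartheta}$ and a local section of the Hopf bundle. Then $F = cu + O(|u|^2)$, where $c$ is a nowhere vanishing function on $V$. So $d \arg F - d\vartheta$ is bounded, and the closed form $\lambda - \lambda_\cN$ is bounded on a punctured neighborhood of $V$. Its period around a fiber circle vanishes, because the circle can be shrunk. As $V$ is simply connected, we obtain $\lambda - \lambda_\cN = dg$, where $g$ and $dg$ are bounded. By averaging we make $g$ invariant.

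Given $\delta, \epsilon > 0$, choose a function $\kappa(r) \in [0, 1]$ which equals $1$ near $r = 0$, is supported in $\{ r < \delta \}$ and satisfies $|r \kappa'(r)| \leq \epsilon$. Let $\xi'$ be the Liouville vector field of $\lambda' = \lambda - d(\kappa g)$. On $\{ 0 < r \leq \delta \}$ we have $\lambda' - \lambda_\cN = d((1 - \kappa) g)$, so that
\begin{align*}
|dr(\xi' - \xi_\cN)| \leq C(1 + \epsilon / r)
\end{align*}
with $C$ independent of $\delta$ and $\epsilon$. By \eqref{eq:model}, for small $\delta$ and $\epsilon$ we have $dr(\xi') \leq -1/(4kr)$ on this set. We also take $\delta$ so small that $\{ r \leq \delta \}$ misses $\bar{\Delta}$.

Choose $\delta_1 > 0$ with $\kappa = 1$ on $\{ r \leq 2\delta_1 \}$. Outside $\{ r < \delta \}$ we have $\xi' = \xi$. By Example \ref{eg:complement}, every $\xi'$-trajectory in $P \setminus (V \cup \bar{\Delta})$ enters $\{ r \leq \delta \}$. It therefore crosses $\{ r = \delta_1 \}$ exactly once, and transversely. Define
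\begin{align*}
\Psi((\xi')^t(p)) = \xi_\cN^t(p), \quad p \in \{ r = \delta_1 \}.
\end{align*}
This map is smooth, injective and equivariant. It is the identity on $\{ 0 < r \leq 2\delta_1 \}$, so it extends over $V$. The forms $\lambda'$ and $\lambda_\cN$ agree on that set, and both are multiplied by $e^t$ under their flows. Hence $\Psi^* \lambda_\cN = \lambda'$.
\end{proof}

\begin{lemma} \label{lem:product}
There is a symplectic embedding $B \setminus \Delta_k \hookrightarrow X \times D(\pi/k)$.
\end{lemma}
\begin{proof}
The hyperplane $H$ is fixed by $G$ and is transverse to $V$. Hence $G$ fixes $\cN |_{V \cap H}$ pointwise. The only fixed point of $G$ in $B$ is the origin, which lies in $\Delta_k$. As $\Psi$ is injective and equivariant, it maps $B \setminus \Delta_k$ into $\cN |_X$.

Over $X$ the connection form $\alpha + 2k \pr^* \lambda_X$ is flat, and $X$ is simply connected. So there is a unitary fiber coordinate $u = re^{i\vartheta}$ over $X$ with $\alpha = d\vartheta - 2k\lambda_X$. In this trivialization
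\begin{align*}
d\lambda_\cN = d((1 - k|u|^2) \lambda_X) + r dr \wedge d\vartheta.
\end{align*}
Consider the injective map
\begin{align*}
\cN |_X \to X \times D(\pi/k), \quad
(p, u) \mapsto \left( \xi_X^{\log (1 - k|u|^2)}(p), u \right).
\end{align*}
Since $\lambda_X(\xi_X) = 0$, it pulls $\lambda_X$ back to $(1 - k|u|^2) \lambda_X$. Hence it is symplectic.
\end{proof}

\section{Proof of Theorem \ref{thm:main}} \label{sec:proof}
By Lemma \ref{lem:product} it remains to embed $X \times D(\pi/k)$ into a thin cylinder. We first immerse a neighborhood of $K$ into $\bC^{n-1}$, then put the immersion in general position along $K$, and finally separate its sheets. We write $m = n - 1$, so that $\dim X = 2m$ and $\dim K = m$.

\subsection{The associated integrable system}
Choose $\gamma \in \bR$ such that none of the $k$ rays $e^{i\gamma} \{ w^k \leq 0 \} \subset \bC$ is vertical. In this subsection we use the Darboux coordinates $x + iy = e^{i\gamma} w$ on $\bC^n$. The sphere $S^m = \{ |x| = 1 \} \subset \bR^n$ is stratified by the orthants. This is the fanifold $\Phi$ cut out on the sphere by the fan of $(\bP^1)^n$, in the sense of \cite{GS}. The map $w \mapsto x / |x|$ sends each open face of $K$ onto a stratum of $\Phi$. The following lemma is the counterpart for $X$ of the lift constructed in \cite{Mor}. Here a single flow replaces the induction on handles.

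\begin{lemma} \label{lem:lift}
There are a neighborhood $U$ of $K$ in $X$ and a symplectic immersion $j \colon U \to T^* S^m$. Its base component $\tilde{\pi} \colon U \to \Phi$ is a submersion with Lagrangian fibers, and it maps each open face of $K$ into a stratum.
\end{lemma}
\begin{proof}
Let $\eta = -\nabla \Re f$, where the gradient is Euclidean. Up to sign, $\eta$ is the Hamiltonian vector field of $\Im f$. Its $j$-th component is $-k \bar{w}_j^{k-1}$. On the cone
\begin{align*}
C = \{ w \in \bC^n \mid w_j^k \in \bR_{\leq 0} \text{ for all } j \}
\end{align*}
this component equals $k |w_j|^{k-2} w_j$. Hence $\eta$ preserves each open face of $C$. By the choice of $\gamma$, on $C \setminus \{ 0 \}$ the ratio $|w| / |x|$ is bounded and
\begin{align*}
\eta(|x|^2) = 2k \sum_j |w_j|^{k-2} x_j^2 > 0.
\end{align*}
Every point of $K \subset C$ has $0 < |x| < 1$. Its $\eta$-trajectory therefore reaches the hypersurface $\{ |x| = 1 \} \subset \bC^n$, and does so transversely. By the implicit function theorem there is a smooth function $\tau$ on a neighborhood $U$ of $K$ in $X$ such that $h(p) = \eta^{\tau(p)}(p)$ lies in $\{ |x| = 1 \}$. We have
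\begin{align*}
h^* \omega_0 = \omega_0 |_X \pm d\tau \wedge d(\Im f) |_X = \omega_0 |_X,
\end{align*}
since $\Im f$ vanishes on $X$ by \eqref{eq:X}. The reduction map
\begin{align*}
\varrho \colon \{ |x| = 1 \} \to T^* S^m, \quad
(x, y) \mapsto (x, y - \langle x, y \rangle x)
\end{align*}
pulls the standard symplectic form back to the restriction of $\omega_0$. So $j = \varrho \circ h$ preserves the symplectic forms. Since the dimensions agree, it is a local symplectomorphism. The assertions on $\tilde{\pi}$ follow.
\end{proof}

\begin{corollary} \label{cor:immersion}
A neighborhood of $K$ in $X$ admits a symplectic immersion into $\bC^m$.
\end{corollary}
\begin{proof}
The Whitney sphere is a Lagrangian immersion $S^m \to \bC^m$. By Weinstein's neighborhood theorem it extends to a symplectic immersion of a small disk bundle in $T^* S^m$. After rescaling the cotangent fibers and $\bC^m$, we obtain a symplectic immersion of any given disk bundle. Choose one which contains $j(K)$ in its interior, and compose with $j$.
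\end{proof}

\subsection{Double points}

\begin{lemma} \label{lem:double}
There are an open neighborhood $U_1$ of $K$ in $X$, a symplectic immersion $\iota \colon U_1 \to \bC^m$ with bounded image, and a compactly supported smooth function $\chi \colon X \to [0, 1]$ such that
\begin{align} \label{eq:separate}
p, q \in U_1, \ p \neq q, \ \iota(p) = \iota(q)
\quad \Longrightarrow \quad
|\chi(p) - \chi(q)| = 1.
\end{align}
\end{lemma}
\begin{proof}
Let $\iota_0 \colon U \to \bC^m$ be the immersion from Corollary \ref{cor:immersion}, and let $U' \subset U$ be a compact neighborhood of $K$. There is $d > 0$ such that no map $C^1$-close to $\iota_0$ identifies two distinct points of $U'$ at distance at most $d$.

Consider the compact sets of pairs and of triples of points of $U'$ with mutual distances at least $d$. Choose functions $H_1, \ldots, H_N \in C_c^\infty(U)$ such that, at each of these pairs and triples, their Hamiltonian vector fields span the direct sum of the tangent spaces. Let $\phi_s$ be the time-one map of $\sum s_i H_i$, and put $\iota_s = \iota_0 \circ \phi_s$. For small $s$, the evaluation of $\iota_s$ at such a pair or triple is submersive in $s$.

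The set $K$ is a finite union of closed faces. Each of them lies in an $m$-dimensional submanifold of $X$, namely the fixed locus of an antiholomorphic symmetry. We apply parametric transversality to products of two and of three of these submanifolds. The diagonal has codimension $2m$ in $(\bC^m)^2$, and codimension $4m > 3m$ in $(\bC^m)^3$. Hence for almost all small $s$, the map $\iota = \iota_s$ has no triple point on $K$, and its double points on $K$ are isolated. By compactness they form finitely many disjoint pairs $\{ p_i, q_i \}$.

Choose $\chi$ equal to $1$ near each $p_i$ and to $0$ near each $q_i$. Suppose that \eqref{eq:separate} fails on every neighborhood of $K$. Then a sequence of offending pairs converges to a pair in $K$ with distance at least $d$ and with the same image. The limit is one of the pairs $\{ p_i, q_i \}$, which contradicts the choice of $\chi$. So \eqref{eq:separate} holds on some $U_1 \subset U'$.
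\end{proof}

\subsection{Separation of sheets}

\begin{lemma} \label{lem:separation}
For every $A > 0$ there is a symplectic embedding $X \times D(A) \hookrightarrow \bC^m \times D(2A)$ with bounded image.
\end{lemma}
\begin{proof}
We replace the disk $D(b)$ with the rectangle $R_b = (0, 1) \times (0, b)$, which is symplectomorphic to it. Its coordinates are denoted by $(s, t)$.

Let $U_0$ be a neighborhood of $K$ with compact closure in $U_1$. The Hamiltonian flow of $\chi$ preserves $\chi$. For a suitable sign, the time-one map of the Hamiltonian $\pm b s \chi(p)$ on $X \times \bR^2$ is
\begin{align*}
\Theta(p, s, t) = (\phi^{bs}(p), s, t + b\chi(p)),
\end{align*}
where $\phi^\tau$ is the Hamiltonian flow of $\pm \chi$. For all small $b > 0$ we have $\phi^\tau(U_0) \subset U_1$ whenever $0 \leq \tau \leq b$. Then $\Theta(U_0 \times R_b) \subset U_1 \times R_{2b}$, and we obtain a symplectic immersion
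\begin{align} \label{eq:fold}
(\iota \times \id) \circ \Theta \colon U_0 \times R_b \to \bC^m \times R_{2b}.
\end{align}

We claim that it is injective. Otherwise $\Theta(U_0 \times R_b)$ contains two points $(p, s, t)$ and $(q, s, t)$ with $p \neq q$ and $\iota(p) = \iota(q)$. By \eqref{eq:separate} we may assume that $\chi(p) = 1$ and $\chi(q) = 0$. Since $\phi^\tau$ preserves $\chi$, the first point has $t \in (b, 2b)$ and the second has $t \in (0, b)$. This is a contradiction.

By Lemma \ref{lem:compression} we can choose $T$ so large that $\xi_X^{-T}(X) \subset U_0$ and that \eqref{eq:fold} is defined for $b = e^{-T} A$. The map
\begin{align*}
X \times R_A \to U_0 \times R_b, \quad
(p, s, t) \mapsto (\xi_X^{-T}(p), s, e^{-T} t)
\end{align*}
is an embedding which multiplies the symplectic form by $e^{-T}$. Compose it with \eqref{eq:fold}, and then with $(z, s, t) \mapsto (e^{T/2} z, s, e^T t)$. The result is a symplectic embedding into $\bC^m \times R_{2A}$ with bounded image.
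\end{proof}

Theorem \ref{thm:main} follows from Lemma \ref{lem:product} and Lemma \ref{lem:separation} with $A = \pi/k$. \qed

\begin{remark} \label{rmk:sharp}
Let $b = a / (k + n - 1)$. The product of one component of $D(kb) \setminus S_k$ with $D(b)^{n-1}$ lies in $B^{2n}(a) \setminus \Delta_k$, and it is symplectomorphic to $D(b)^n$. By non-squeezing, the constant $2a/k$ in Theorem \ref{thm:main} cannot be replaced with anything smaller than $a / (k + n - 1)$.
\end{remark}

\section{Removable sets}

\subsection{Proof of Theorem \ref{thm:grid}}
After an integral translation we may assume that $U \subset Q^n$, where $Q = (0, N)^2$. Put
\begin{align*}
k = N^2, \quad A = \frac{ck}{2n} > k, \quad D = D(A), \quad
\Omega = Q^n \setminus \Gamma^n, \quad \Omega' = D^n \setminus \Delta_k.
\end{align*}
We have $\Omega' \subset B^{2n}(nA) \setminus \Delta_k$, which embeds into $Z^{2n}(c)$ by Theorem \ref{thm:main}. So it suffices to embed $\Omega$ into $\Omega'$.

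Regard $\bar{Q}$ as a subset of $D$ by an area preserving embedding. The set $Q \setminus \Gamma$ consists of $k$ open cells of area $1$, and $D \setminus S_k$ consists of $k$ sectors of area $A/k > 1$. Choose an area preserving embedding $e \colon Q \setminus \Gamma \to D \setminus S_k$ which sends different cells to different sectors. Exhaust $Q \setminus \Gamma$ by sets $C_j \subset \Int C_{j+1}$, $j \geq 1$, each of which consists of one closed disk in every cell.

\begin{lemma} \label{lem:planar}
There is a smooth path $g_t$, $t \geq 1$, of compactly supported area preserving diffeomorphisms of $D$ such that $g_t = e$ near $C_j$ for all $t \geq j$.
\end{lemma}
\begin{proof}
Any two orientation preserving embeddings of a finite disjoint union of closed disks into $D$ are related by a compactly supported isotopy. If they agree near smaller disks, one inside each of the given ones, then the isotopy can be taken stationary near the smaller disks. The complement of the disks is connected. So by Moser's argument, both statements hold for area preserving embeddings and isotopies. The first statement gives $g_1$. The second, applied to $g_j$ and $e$ on a slight enlargement of $C_{j+1}$, extends the path from time $j$ to time $j + 1$. We take the path constant near integer times.
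\end{proof}

The products $G_t = g_t \times \cdots \times g_t$ form a Hamiltonian isotopy of $D^n$. A point of $Q^n$ lies in $\Omega$ exactly when one of its coordinates lies in some $\Int C_j$. In that case its image under $G_t$ lies in $\Omega'$ for all $t \geq j$. Hence there is an exhaustion of $\Omega$ by compact sets $\Omega_j \subset \Int \Omega_{j+1}$ such that $G_t(\Omega_j) \subset \Omega'$ for $t \geq j$.

We pass to the limit as in \cite{PV}. Cut off the Hamiltonian of $G_t$ outside a neighborhood of the compact set $\bigcup_{j \leq t \leq j+1} G_t(\Omega_j) \subset \Omega'$. This gives a symplectomorphism $\theta_j$ of $\Omega'$ with $\theta_j \circ G_j = G_{j+1}$ on $\Omega_j$. The embeddings
\begin{align*}
(\theta_{j-1} \circ \cdots \circ \theta_1)^{-1} \circ G_j \colon \Omega_j \to \Omega'
\end{align*}
extend one another. Their union is the required embedding of $\Omega$. \qed

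\subsection{Proof of Theorem \ref{thm:size}}
For the upper bound, let $\delta = (b / 3n)^{1/2}$ and $E = \delta \Gamma^n \cap B^{2n}(a)$. By Theorem \ref{thm:grid} with $c = 3n$ and rescaling, the complement of $E$ embeds into $Z^{2n}(b)$. Up to constants depending only on $n$, the ball meets at most $a^n / \delta^{2n}$ cubes of the lattice $\delta \bZ^{2n}$, and each cube contributes at most $\delta^n$ to $\cH^n(E)$. This gives the upper bound. The set $E$ is contained in finitely many $n$-planes, so its Minkowski dimension is at most $n$.

The lower bound rests on the following theorem.

\begin{theorem}[\cite{Sik}] \label{thm:Sikorav}
Every closed Lagrangian submanifold of $Z^{2n}(b)$ bounds a disk in $\bC^n$ whose symplectic area lies in $(0, b]$.
\end{theorem}

We also use an elementary estimate. Let $A \subset \bC^n$ be a compact set whose $t$-neighborhood has volume at most $M t^{d}$ for all small $t$. Covering a set $E$ by small balls, we obtain
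\begin{align} \label{eq:covering}
\vol \{ v \in \bC^n \mid (A + v) \cap E \neq \emptyset \} \leq C M \cH^d(E),
\end{align}
where $\vol$ is the outer Lebesgue measure and $C$ depends only on $d$.

\begin{lemma} \label{lem:periods}
Let $n \geq 3$, and let $E \subset B^{2n}(a)$ be relatively closed with $\cH^n(E) < \infty$. Suppose that $B^{2n}(a) \setminus E$ embeds symplectically into $Z^{2n}(b)$. If $L \subset B^{2n}(a) \setminus E$ is a closed Lagrangian on which all periods of $\lambda_0$ lie in $T\bZ$, with $T > 0$, then $T \leq b$.
\end{lemma}
\begin{proof}
Since $n < 2n - 2$, we have $\cH^{2n-2}(E) = 0$. A smooth loop in $B^{2n}(a) \setminus E$ bounds a smooth disk in $B^{2n}(a)$. By \eqref{eq:covering} with $d = 2n - 2$, almost every small translate of the disk misses $E$. Hence the loop is contractible in $B^{2n}(a) \setminus E$. It follows that the embedding $\varphi$ preserves all periods of $\lambda_0$. Every disk with boundary on $\varphi(L)$ thus has area in $T\bZ$, and Theorem \ref{thm:Sikorav} applies.
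\end{proof}

Now write $a = \pi R^2$ and $b = \pi r^2$. Let $E$ be as in Theorem \ref{thm:size}; we may assume that $\cH^n(E) < \infty$. For $\sqrt{2} r < \rho < R$ consider the closed Lagrangian submanifold
\begin{align*}
L_\rho = \{ \rho e^{i\theta} x \mid \theta \in \bR, \ x \in \bR^n, \ |x| = 1 \}
\end{align*}
studied by Polterovich \cite{Pol}. On it we have $\lambda_0 = \frac{1}{2} \rho^2 d\theta$, where $\theta$ is well defined modulo $\pi$. So the periods of $\lambda_0$ on $L_\rho$, and on each of its translates, lie in $\frac{1}{2} \pi \rho^2 \bZ$. We have $\frac{1}{2} \pi \rho^2 > b$. By Lemma \ref{lem:periods}, the translate $L_\rho + v$ meets $E$ whenever $|v| < R - \rho$.

For small $t$, the $t$-neighborhood of $L_\rho$ has volume at most a constant times $\rho^n t^n$. From \eqref{eq:covering} with $d = n$ we obtain
\begin{align*}
(R - \rho)^{2n} \leq C \rho^n \cH^n(E)
\end{align*}
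with $C$ depending only on $n$. Letting $\rho$ tend to $\sqrt{2} r$ gives the lower bound. In particular, the Hausdorff dimension of $E$ is at least $n$, and hence so is its lower Minkowski dimension. \qed

\subsection{Proof of Corollary \ref{cor:applications}}
(1)
Guth \cite{Gut} proved that there is a constant $C = C(n)$ with the following property. A polydisk with factors of areas $a_1 \leq \cdots \leq a_n$ embeds symplectically into one with factors of areas $a'_1 \leq \cdots \leq a'_n$, provided that $C a_1 \leq a'_1$ and $C a_1 \cdots a_n \leq a'_1 \cdots a'_n$. The image in Theorem \ref{thm:main} is bounded, so it lies in a polydisk with $a_1 = 2a/k$. Take $a'_1 = \cdots = a'_{n-1} = 2Ca/k$ and $a'_n$ large. The target lies in $B^{2n-2}(2(n-1)Ca/k) \times \bC$.

(2)
We use Mohnke's construction \cite{Moh}, as in \cite{OS}. Suppose that there is no such chord. By compactness there is none of length at most $T$, for some $T > 2a/k$. Let $\phi^t$ be the Reeb flow. The map
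\begin{align*}
\Lambda \times (0, T) \times (0, 1) \to B^{2n}(a), \quad
(p, t, s) \mapsto \sqrt{s} \, \phi^t(p)
\end{align*}
is then an embedding. It pulls $\lambda_0$ back to $s \, dt$, and its image misses the cone $\Delta_k$. Take a simple closed curve in $(0, T) \times (0, 1)$ enclosing an area $T' \in (2a/k, T)$. Its product with $\Lambda$ is a closed Lagrangian in $B^{2n}(a) \setminus \Delta_k$ with periods in $T' \bZ$. This contradicts Theorem \ref{thm:main} and Lemma \ref{lem:periods}. \qed

\end{document}
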